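\documentclass[11pt, oneside]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Return times beyond amenability]{The multiple term return times theorem beyond amenability: spheres, balls and convolution powers}
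\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A30, 37A15, 22F10}
\keywords{Return times theorem, Wiener-Wintner, free groups, spherical averages, joinings}

\begin{document}

\begin{abstract}
We prove Bourgain's return times theorem, and Rudolph's extension of it to any number of terms, for three families of averages on groups that need not be amenable: spheres in a free group, convolution powers of a symmetric probability measure on an arbitrary countable group, and balls in a lattice of isometries of real hyperbolic space. There is no Ces\`aro averaging over the radius, and no mixing or spectral gap is assumed. The three results follow from one closure theorem for a class of generic points. Its proof uses no structure theory: the role of the characteristic factors is played by infinitely many independent samples from the limit distribution of the weight. We also obtain Wiener-Wintner theorems for these averages.
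\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Background and contents}
Let $\Gamma$ be a countable group, let $(\beta_n)$ be a sequence of probability measures on $\Gamma$, and let $f_1,\dots,f_k$ be bounded measurable functions on probability spaces $(X_1,\mu_1),\dots,(X_k,\mu_k)$ with measure-preserving actions of $\Gamma$. The \emph{return times averages} are
\begin{equation}\label{e:rt}
\sum_{g\in\Gamma}\beta_n(g)\,f_1(gx_1)f_2(gx_2)\cdots f_k(gx_k).
\end{equation}
When the $k$ systems are fixed in advance, these are ordinary ergodic averages on the product. A return times theorem allows each system, and each function, to be chosen \emph{after} the points of all the preceding systems are known.

The quantifiers are most easily recorded by recursion. Call a bounded function $a:\Gamma\to\C$ a \emph{$0$-good weight} for $(\beta_n)$ if $\sum_g\beta_n(g)a(g)$ converges as $n\to\infty$. Call it \emph{$k$-good} if, for every measure-preserving action of $\Gamma$ on a probability space $(X,\mu)$ and every $f\in L^\infty(\mu)$, the weight $g\mapsto a(g)f(gx)$ is $(k-1)$-good for $\mu$-a.e.\ $x$. We say that \emph{the $k$-term return times theorem holds} for $(\beta_n)$ if the constant weight $1$ is $k$-good. The case $k=1$ is the pointwise ergodic theorem for bounded functions.

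\begin{theorem}[Bourgain for $k=2$, Rudolph in general]\label{t:Z}
Let $\Gamma=\Z$, and let $\beta_n$ be uniform on $\{1,\dots,n\}$. Then the $k$-term return times theorem holds for every $k$.
\end{theorem}

Bourgain's theorem \cite{Bourgain} was given shorter proofs by Bourgain, Furstenberg, Katznelson and Ornstein \cite{BFKO} and by Rudolph \cite{Rud94}. The general case is in \cite{Rud98}, and Zorin-Kranich reproved it in \cite{ZKcube} using the structure theory of Host and Kra \cite{HK}. For other groups, Ornstein and Weiss \cite{OW} obtained the case $k=2$ for a class of amenable groups, and Zorin-Kranich \cite{ZKamen} obtained it for tempered F\o lner sequences in all amenable groups. Recent work on $\Z$ has turned to sparse times; see for example the Wiener-Wintner theorem along the primes \cite{primes}.

The case $k=1$ is known far beyond amenable groups. The model result is the following.

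\begin{theorem}[Nevo and Stein \cite{NS}]\label{t:NS}
Let $\sigma_n$ be the uniform measure on the words of length $n$ in a free group of finite rank at least two. For every measure-preserving action and every $f\in L^p$ with $p>1$, the averages $\sum_g\sigma_{2n}(g)f(gx)$ converge almost everywhere.
\end{theorem}

Mean convergence goes back to Guivarc'h \cite{Gui}. Bufetov \cite{Buf} gave a martingale proof of Theorem \ref{t:NS}, and Tao \cite{Tao} showed that it fails for $p=1$. The corresponding statement for even convolution powers of a symmetric measure follows from theorems of Stein \cite{Stein} and Rota \cite{Rota}. For balls in lattices, see Gorodnik and Nevo \cite{GN} and Bowen and Nevo \cite{BN19}.

It is natural to ask whether these averages satisfy the return times theorem. To our knowledge this was open in each of the three settings, already for $k=2$. There are two obstacles. The known proofs need F\o lner sets in $\Gamma$, in order to show that limits of empirical measures are invariant. For $k\ge3$ they also rely on the structure of joinings of $\Z$-actions, and no Host-Kra theorem is available for a free group.

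\subsection{Goals and outline}
Our goal is to prove that the $k$-term return times theorem holds, for every $k$, for
\begin{enumerate}
\item the spheres of even radius, and those of odd radius, in a free group;
\item the even, and the odd, convolution powers of a symmetric probability measure on any countable group;
\item the balls in a lattice of isometries of real hyperbolic space, such as a surface group.
\end{enumerate}
This is Theorem \ref{t:main}. The paper is arranged as follows.
\begin{itemize}
\item Notation and two lemmas from probability are collected in \S\ref{s:prelim}.
\item In \S\ref{s:schemes} we define \emph{averaging schemes} and \emph{completely regular points}.
\item In \S\ref{s:ex} we show that each of the three families comes from a scheme. One computation for the free group is left to Appendix \ref{a:sector}.
\item In \S\ref{s:criterion} we prove a criterion for convergence relative to a factor (Proposition \ref{p:key}).
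\item In \S\ref{s:rtt} we prove the closure theorem (Theorem \ref{t:closure}), and deduce the return times theorem and a Wiener-Wintner theorem (Corollary \ref{c:WW}).
\end{itemize}

For the first obstacle we follow Bufetov \cite{Buf} and Bowen and Nevo \cite{BN13,BN19}, and write the averages on $\Gamma$ in terms of an amenable action on an auxiliary space. A point of that space is shared by all $k$ systems, so the amenable return times theorem does not apply to this action.

Several ingredients of the rest of the proof have precedents. Testing a weight against its own limit distribution is the idea of \cite{BFKO}. The passage from that test to all systems, by disintegrating a joining, is close to the argument of Lesigne, Rittaud and de la Rue on weak disjointness \cite{LRR}. Limit laws along measurably selected lengths are used in \cite{OpenAI}. Completely regular points are related to the fully generic points of \cite{Rud98} and to the generic cubes of \cite{ZKcube}. The new step, which removes the second obstacle, is to adjoin infinitely many independent samples of the limit distribution to the weight. Exchangeability then gives a conditional independence between the weight and one further sample, and Proposition \ref{p:key} transfers it to an arbitrary system.

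\section{Preliminary}\label{s:prelim}

\subsection{Notations and conventions}
A \emph{$\Gamma$-space} is a compact metrizable space on which $\Gamma$ acts by homeomorphisms. A \emph{morphism} is a continuous equivariant map. Finite and countable products carry the diagonal action. Measures on $\Gamma$-spaces are Borel probability measures, and $\mu=\int\mu_z\,d\mu(z)$ denotes the ergodic decomposition of an invariant measure. Test functions are real-valued.

Conditional laws are always chosen to depend in a Borel way on all parameters. We write $A\perp B\mid V$ if $A$ and $B$ are conditionally independent given $V$.

Suppose that $\alpha$ on $Z\times Y$ and $\rho$ on $Y\times X$ have the same marginal on $Y$. Their \emph{relatively independent joining} $\alpha\otimes_Y\rho$ is the measure on $Z\times Y\times X$ with marginals $\alpha$ and $\rho$ under which the outer coordinates are conditionally independent given the middle one. It is invariant if $\alpha$ and $\rho$ are. A measure of this form will be called \emph{split}. When a measure on $Z\times Y$ appears to the right of $\otimes_Y$, its two coordinates are understood to be exchanged.

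\subsection{Key lemmas}
The first lemma is the usual route to de Finetti's theorem; see \cite[Lemma 1.3]{Kal}.

\begin{lemma}\label{l:kal}
If $(A,V)$ and $(A,\widetilde V)$ have the same law and $V$ is a function of $\widetilde V$, then $A\perp\widetilde V\mid V$.
\end{lemma}

\begin{proof}
For bounded $\phi$, the variables $\E[\phi(A)\mid V]$ and $\E[\phi(A)\mid\widetilde V]$ have the same $L^2$-norm. The first is an orthogonal projection of the second, so they are equal.
\end{proof}

\begin{lemma}\label{l:borel}
Let $(S_j,T_j,R_j)$ converge in law to $(S,T,R)$ in a product of three compact metric spaces. Suppose that $\E\chi(S_j)\to\E\chi(S)$ and $\E\Psi(T_j)\to\E\Psi(T)$ for all bounded Borel functions $\chi,\Psi$. Then, for all such $\chi,\Psi$ and every continuous $\Phi$,
\[
\E\big[\chi(S_j)\Psi(T_j)\Phi(S_j,T_j,R_j)\big]\to\E\big[\chi(S)\Psi(T)\Phi(S,T,R)\big].
\]
\end{lemma}

\begin{proof}
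Approximate $\chi$ and $\Psi$, in $L^1$ of the laws of $S$ and $T$, by continuous $\chi'$ and $\Psi'$ with the same bounds. The hypothesis applied to $|\chi-\chi'|$ and $|\Psi-\Psi'|$ controls the error for large $j$.
\end{proof}

\section{Averaging schemes and completely regular points}\label{s:schemes}

\subsection{Definitions}

\begin{definition}\label{d:scheme}
Let $H$ be a standard Borel group with a Borel measure-preserving action on a standard probability space $(\Omega,\PP)$. Let $c:H\times\Omega\to\Gamma$ be a Borel cocycle, so that $c(h'h,\omega)=c(h',h\omega)c(h,\omega)$, and let $(\eta_n)$ be probability measures on $H$. For a $\Gamma$-space $Z$ and a bounded Borel function $\Psi$ on $\Omega\times Z$, put
\[
h(\omega,z):=(h\omega,\,c(h,\omega)z),\qquad Q_n\Psi(\omega,z):=\int_H\Psi(h(\omega,z))\,d\eta_n(h).
\]
These data form an \emph{averaging scheme} for $\Gamma$ if the following hold.
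\begin{itemize}
\item[(S1)] For every $h\in H$, the total variation norm of $h\eta_n-\eta_n$ tends to $0$.
\item[(S2)] For every ergodic measure $\mu$ on a $\Gamma$-space and every bounded Borel $\Psi$, we have $Q_n\Psi\to\int\Psi\,d(\PP\otimes\mu)$ at $\PP\otimes\mu$-a.e.\ point.
\end{itemize}
\end{definition}

Fix a scheme. If $\mu$ is invariant but not necessarily ergodic, then (S2) and Fubini's theorem give
\begin{equation}\label{e:erg}
Q_n\Psi(\omega,z)\to\int\Psi\,d(\PP\otimes\mu_z)\qquad\text{for $\PP\otimes\mu$-a.e. }(\omega,z).
\end{equation}

\begin{definition}
A point $z$ of a $\Gamma$-space $Z$ is \emph{generic} for an invariant measure $m$ if, for every bounded Borel $u$ on $\Omega$ and every $\phi\in C(Z)$,
\begin{equation}\label{e:generic}
Q_n(u\otimes\phi)(\omega,z)\to\int u\,d\PP\int\phi\,dm\qquad\text{for $\PP$-a.e. }\omega.
\end{equation}
It is \emph{regular} if it is generic for an ergodic measure, which is then denoted by $m_z$.
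\end{definition}

We have $|Q_n(u\otimes\phi)|\le\norm{\phi}_\infty Q_n|u|$, and $Q_n|u|\to\norm{u}_1$ a.e.\ by (S2) for the one-point space. Hence it is enough to check \eqref{e:generic} for $u$ in a countable family dense in $L^1(\PP)$ and $\phi$ in a countable family with dense span in $C(Z)$. It follows that the regular points form a Borel set on which $z\mapsto m_z$ is Borel. Also, for $u=1$, the exceptional set in \eqref{e:generic} can be taken independent of $\phi$.

\begin{lemma}\label{l:reg}
\begin{enumerate}
\item[(a)] If $\mu$ is invariant, then $\mu$-a.e.\ $z$ is regular and $m_z=\mu_z$. In particular, if $z$ is regular, then $m_{z'}=m_z$ for $m_z$-a.e.\ $z'$.
\item[(b)] If $\pi$ is a morphism and $z$ is regular, then $\pi z$ is regular and $m_{\pi z}=\pi_*m_z$. A point of a countable product is regular if all its finite truncations are.
\item[(c)] If $z$ is regular, $\mu$ is invariant, and $(z,x)$ is regular for $\mu$-a.e.\ $x$, then $\int m_{(z,x)}\,d\mu(x)=m_z\otimes\mu$.
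\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{e:erg} and Fubini's theorem. Part (b) holds because factors and inverse limits of ergodic measures are ergodic. For (c), the invariance of $\mu$ gives
\[
\int Q_n(1\otimes\phi\otimes\psi)(\omega,z,x)\,d\mu(x)=Q_n(1\otimes\phi)(\omega,z)\int\psi\,d\mu .
\]
Integrate in $\omega$ and let $n\to\infty$.
\end{proof}

\subsection{Cubes over a point}
Put $Z^{[0]}=Z$ and $Z^{[r+1]}=Z^{[r]}\times Z^{[r]}$. We identify $(Z\times Y)^{[r]}$ with $Z^{[r]}\times Y^{[r]}$.

\begin{definition}
Let $z$ be a point, possibly random, of $Z$, and set $z^{[0]}=z$. If the random point $z^{[r]}\in Z^{[r]}$ has been defined and is almost surely regular, draw $z'$ from $m_{z^{[r]}}$ and set $z^{[r+1]}=(z^{[r]},z')$. A point $z$ is \emph{completely regular} if $z^{[r]}$ is defined for every $r$. We then write $\tau_z^r$ for the law of $z^{[r]}$.
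\end{definition}

The completely regular points form a Borel set. By construction, if $z$ is completely regular, then so is $(z,z')$ for $m_z$-a.e.\ $z'$, and
\begin{equation}\label{e:markov}
\tau_z^{r+1}=\int\tau^r_{(z,z')}\,dm_z(z').
\end{equation}

\begin{lemma}\label{l:cube}
\begin{enumerate}
\item[(a)] Let $\pi$ be a morphism. If $z^{[r]}$ is defined, then so is $(\pi z)^{[r]}$, and it has the law of the coordinatewise image of $z^{[r]}$.
\item[(b)] If $\mu$ is invariant, then $\mu$-a.e.\ point is completely regular, and $\mu^{[r]}:=\int\tau_z^r\,d\mu(z)$ is invariant.
\item[(c)] If $z$ is completely regular, then $\int m_p\,d\tau_z^r(p)=(m_z)^{[r]}$ for every $r$.
\item[(d)] If $z$ is completely regular, then so is $(z,z_1,z_2,\dots)$ for $m_z^{\otimes\N}$-a.e.\ $(z_1,z_2,\dots)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{l:reg}(b) by induction on $r$.

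For (b), suppose that $\mu^{[r]}$ is defined and invariant. By Lemma \ref{l:reg}(a), almost every point for this measure is regular, and
\begin{equation}\label{e:HK}
\mu^{[r+1]}=\int\delta_p\otimes m_p\,d\mu^{[r]}(p)=\int m_p\otimes m_p\,d\mu^{[r]}(p).
\end{equation}
The last measure is invariant. (These are the cube measures of \cite{HK}.)

Part (c) is trivial for $r=0$. Assume it for $r$, in all $\Gamma$-spaces. By \eqref{e:markov}, the inductive hypothesis and Lemma \ref{l:reg}(c),
\[
\int m_p\,d\tau_z^{r+1}(p)=\int (m_{(z,z')})^{[r]}\,dm_z(z')=(m_z\otimes m_z)^{[r]}.
\]
Since $m_z$ is ergodic, \eqref{e:markov} and Lemma \ref{l:reg}(a) show that the right-hand side is $(m_z)^{[r+1]}$.

For (d), suppose that $p=(z,z_1,\dots,z_l)$ is completely regular. Then so is $(p,p')$ for $m_p$-a.e.\ $p'$, and the first coordinate of $p'$ has law $m_z$. By (a) and induction on $l$, all finite truncations of $(z,z_1,z_2,\dots)$ are almost surely completely regular. Part (a), the second assertion of Lemma \ref{l:reg}(b), and induction on $r$ then give the claim for the infinite sequence.
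\end{proof}

\section{Examples}\label{s:ex}

In each example we construct a scheme for a subgroup $\Gamma_0\le\Gamma$ of index at most two, and we show that the averages on $\Gamma$ converge at every regular point. Here a $\Gamma$-space is regarded as a $\Gamma_0$-space.

In the first two examples, $H$ is an increasing union of compact groups $H_n$, and $\eta_n$ is the Haar measure of $H_n$. Then (S1) is immediate. The operators $Q_n$ are conditional expectations on decreasing $\sigma$-algebras, so they converge a.e.\ and in $L^2$, and only the limit has to be identified. An ergodic $\Gamma_0$-system is a $\Gamma_0$-invariant piece of positive measure of the induced $\Gamma$-system. A function of mean zero on that piece, extended by zero, belongs to the $\Gamma$-invariant space
\[
\HH:=\{f\in L^2: f\text{ is orthogonal to all $\Gamma_0$-invariant functions}\}.
\]
Therefore (S2) holds once we show, for every $\Gamma$-system and every bounded $u$ depending on finitely many coordinates of $\omega$, that
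\begin{equation}\label{e:suff}
Q_nu\to\int u\,d\PP\qquad\text{and}\qquad Q_n(u\otimes f)\to0\quad(f\in\HH)\qquad\text{in }L^2.
\end{equation}

\subsection{Spheres in free groups}\label{ss:free}
Let $\Gamma$ be free of rank $\ell\ge2$, and put $q=2\ell-1$. Let $\sigma_n$ be uniform on the set $S_n$ of reduced words of length $n$, and let $\Gamma_0$ consist of the words of even length.

\begin{proposition}\label{p:free}
There is a scheme for $\Gamma_0$ with the following property. For every regular point $z$ of a $\Gamma$-space $Z$ and every $\phi\in C(Z)$, the averages $a_n=\sum_g\sigma_n(g)\phi(gz)$ converge along the even integers, with limit $\int\phi\,dm_z$, and they converge along the odd integers.
\end{proposition}

\begin{proof}
Let $\Omega$ be the space of infinite reduced words $\omega=\omega_1\omega_2\cdots$, with the uniform Markov measure $\PP$. For each letter $t$, fix a bijection $e_t$ from the letters other than $t^{-1}$ onto $\Z/q\Z$. The \emph{code} of $\omega$ is the sequence $(e_{\omega_{i+1}}(\omega_i))_{i\ge1}$.

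Let $H_n=(\Z/q\Z)^n$. For $h\in H_n$, let $\omega'=h\omega$ be the unique reduced word that agrees with $\omega$ beyond position $n$ and whose code is the code of $\omega$ plus $h$. Given $\omega_{n+1},\omega_{n+2},\dots$, the first $n$ letters of $\omega$ are uniform among $q^n$ possibilities, which $H_n$ permutes simply transitively. So we obtain a measure-preserving action of $H=\bigcup H_n$, with the cocycle
\[
c(h,\omega)=(\omega_1'\cdots\omega_n')(\omega_1\cdots\omega_n)^{-1}\in\Gamma_0 .
\]
We check \eqref{e:suff} in Appendix \ref{a:sector}.

Let $b_n=\int Q_n(1\otimes\phi)(\omega,z)\,d\PP(\omega)$, so that $b_n\to\int\phi\,dm_z$. With $\eta_n$-probability $1/q$ we have $h\in H_{n-1}$. Otherwise $\omega_n'\neq\omega_n$, and $c(h,\omega)$ is a reduced word of length $2n$. Each word of $S_{2n}$ arises from exactly $q-1$ values of $\omega_{n+1}$, so $c(h,\omega)$ is then uniform on $S_{2n}$. Hence
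\[
b_n=q^{-1}b_{n-1}+(1-q^{-1})a_{2n},
\]
and $a_{2n}\to\int\phi\,dm_z$.

Now apply this to $\sum_s\sigma_1(s)\,\phi\circ s$. Since $(q+1)\,\sigma_1*\sigma_{2n}=q\sigma_{2n+1}+\sigma_{2n-1}$, the sequence $qa_{2n+1}+a_{2n-1}$ converges. As $(a_n)$ is bounded and $q>1$, the sequence $a_{2n+1}$ converges.
\end{proof}

\subsection{Convolution powers}\label{ss:walk}
Let $\theta$ be a symmetric probability measure on a countable group $\Gamma$. We may assume that its support generates $\Gamma$. Let $\Gamma_0$ consist of the products of an even number of elements of the support.

\begin{proposition}\label{p:walk}
There is a scheme for $\Gamma_0$ for which the conclusion of Proposition \ref{p:free} holds with $\theta^{*n}$ in place of $\sigma_n$.
\end{proposition}

\begin{proof}
Let $\Omega=\T^\N$ with Haar measure, and let $H_n=\T^n$ translate the first $n$ coordinates. Choose a Borel map $s:\T\to\operatorname{supp}\theta$ with distribution $\theta$. Put $s_n(\omega)=s(\omega_1)\cdots s(\omega_n)$, and let $c(h,\omega)=s_n(h\omega)s_n(\omega)^{-1}$ for $h\in H_n$.

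The operator $\Pi f=\sum_g\theta(g)f\circ g$ is a self-adjoint contraction. If $\Pi f=\pm f$, then $\Pi^2f=f$, and $f$ is $\Gamma_0$-invariant by strict convexity. So $\Pi^n\to0$ strongly on $\HH$. Suppose that $u$ depends on the first $l$ coordinates and $n\geq l$. Then $Q_nu=\int u\,d\PP$, and for $f\in\HH$ we have
\[
Q_n(u\otimes f)(\omega,x)=(\Pi^{n-l}f_u)(s_n(\omega)^{-1}x),\qquad f_u:=\int u(\omega')\,f\circ s_l(\omega')\,d\PP(\omega')\in\HH .
\]
This proves \eqref{e:suff}.

By the symmetry of $\theta$, we have $\int Q_n(1\otimes\phi)(\omega,z)\,d\PP(\omega)=\sum_g\theta^{*2n}(g)\phi(gz)$. This settles the even powers. For the odd powers, replace $\phi$ by $\sum_g\theta(g)\,\phi\circ g$.
\end{proof}

\subsection{Balls in hyperbolic lattices}\label{ss:lattice}
Let $d\ge2$, and let $\Gamma$ be a lattice in the group $G$ of orientation-preserving isometries of $\mathbb H^d$. Fix $o\in\mathbb H^d$ with trivial stabilizer in $\Gamma$, and put
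\[
G_t=\{g\in G:\dist(o,go)\le t\},\qquad\Gamma_t=\Gamma\cap G_t .
\]

\begin{proposition}\label{p:lattice}
There is a scheme for $\Gamma_0=\Gamma$ such that, for every regular point $z$ and every continuous $\phi$,
\[
\lim_{t\to\infty}\frac1{\#\Gamma_t}\sum_{\gamma\in\Gamma_t}\phi(\gamma z)=\int\phi\,dm_z .
\]
\end{proposition}

\begin{proof}
Normalize the Haar measure $|\cdot|$ on $G$ so that $\Omega=G/\Gamma$ has measure one. For small $\varepsilon_0$, the set $G_{\varepsilon_0}$ injects into $\Omega$. Choose a Borel section $s:\Omega\to G$ with $s(g\Gamma)=g$ for $g\in G_{\varepsilon_0}$, and put $c(h,\omega)=s(h\omega)^{-1}hs(\omega)$.

In the upper half-space model with $o=(0,1)$, let $H\cong\R^{d-1}$ be the group of horizontal translations $h_v$. Let $\eta_n$ be uniform on $\{|v|\le n\}$. Then (S1) holds. If $\mu$ is ergodic, so is the induced action of $G$ on $\PP\otimes\mu$. By Moore's theorem \cite{Moore}, a closed noncompact subgroup of $G$ is ergodic in every ergodic probability-preserving action of $G$. Thus (S2) follows from Wiener's ergodic theorem for Euclidean balls \cite{Wiener}.

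We have $|v|=2\sinh\big(\tfrac12\dist(o,h_vo)\big)$. Under the substitution $\rho=2\sinh(\tau/2)$, the radial density $\sinh^{d-1}\tau\,d\tau$ becomes $\rho^{d-2}J(\rho)\,d\rho$, where $J(\rho)=\rho(1+\rho^2/4)^{(d-2)/2}$. Let $\lambda_t$ be the probability measure on $H\cap G_t$ with density proportional to $J(|v|)$, and let $m_K$ be the Haar measure of the stabilizer $K$ of $o$. Then $m_K*\lambda_t*m_K$ is the uniform measure on $G_t$.

The function $J$ is increasing, and $J(\rho)\asymp\rho^{d-1}$ for $\rho\ge1$. So, by integration by parts, if the averages of a bounded function over the balls $\{|v|\le n\}$ converge, then its $\lambda_t$-averages converge to the same limit.

Let $\phi\ge0$, let $0<\varepsilon<\varepsilon_0$, and put $O=G_\varepsilon$. Apply \eqref{e:generic} with $u$ the indicator of $O\Gamma$, pass to the $\lambda_t$-averages, and integrate over $\omega\in O\Gamma$. This gives
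\[
\sum_{\gamma\in\Gamma}w_t(\gamma)\phi(\gamma z)\to|O|^2\int\phi\,dm_z,\qquad w_t(\gamma):=\int_O\int\1_O(hg\gamma^{-1})\,d\lambda_t(h)\,dg .
\]
Since $KO=O$, we may replace $\lambda_t$ by the uniform measure on $G_t$. Hence
\[
w_t(\gamma)=\frac1{|G_t|}\int_O\int_O\1_{G_t}(g'\gamma g^{-1})\,dg'\,dg,
\qquad\text{so}\qquad
\1_{\Gamma_{t-2\varepsilon}}\le\frac{|G_t|}{|O|^2}\,w_t\le\1_{\Gamma_{t+2\varepsilon}} .
\]
We have $|G_{t+2\varepsilon}|/|G_t|\to e^{2(d-1)\varepsilon}$. Letting $\varepsilon\to0$, we obtain $|G_t|^{-1}\sum_{\gamma\in\Gamma_t}\phi(\gamma z)\to\int\phi\,dm_z$. The case $\phi=1$ gives $\#\Gamma_t\sim|G_t|$, and the proposition follows by linearity.
\end{proof}

\section{A relative criterion for convergence}\label{s:criterion}

We return to an arbitrary scheme. Let $Z,Y,X$ be $\Gamma$-spaces. If $p=(z,y,x)$ is a point for which $(z,y)$ and $(y,x)$ are regular, then $m_{(z,y)}$ and $m_{(y,x)}$ have the common marginal $m_y$, and we put
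\[
\kappa_p:=m_{(z,y)}\otimes_Ym_{(y,x)} .
\]
We call $p$ a \emph{split point} if it is regular and $m_p$ is split, that is, if it is regular and $m_p=\kappa_p$.

Throughout this section, $\alpha$ is a measure on $Z\times Y$ that is carried by regular points and has an invariant marginal on $Y$. The measure $\alpha$ itself need not be invariant. The measure
\[
\bar\alpha:=\int m_p\,d\alpha(p)
\]
is invariant and has the same marginal on $Y$.

\begin{lemma}\label{l:split}
Let $\rho$ be an invariant measure on $Y\times X$ with the same marginal on $Y$ as $\alpha$. Draw $(U,V,\xi)$ from $\alpha\otimes_Y\rho$, and then draw $(U',V',\xi')$ from $\kappa_{(U,V,\xi)}$. Then
\begin{enumerate}
\item[(a)] $(U,U')\perp(\xi,\xi')\mid(V,V')$;
\item[(b)] the law of $(U',V',\xi')$ is $\bar\alpha\otimes_Y\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
First draw $V'$ from $m_V$. This uses only $V$, so $U\perp\xi\mid(V,V')$. Then $U'$ is drawn using only $(U,V,V')$, and $\xi'$ is drawn independently using only $(\xi,V,V')$. This proves (a).

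By (a), $\E[\phi(U')\mid V,\xi,V',\xi']$ is a function of $(V,V')$. By \eqref{e:HK}, the pairs $(V,\xi)$ and $(V',\xi')$ are exchangeable, so the conditional law of $V$ given $(V',\xi')$ is $m_{V'}$. Thus $\E[\phi(U')\mid V',\xi']$ is a function of $V'$. The law of $(U',V',\xi')$ is therefore split, and its marginals are $\bar\alpha$ and $\rho$.
\end{proof}

The next result says that it is enough to test $\alpha$ against its own limit distribution.

\begin{proposition}\label{p:key}
Suppose that $\alpha\otimes_Y\bar\alpha$-a.e.\ point of $Z\times Y\times Z$ is a split point. Let $X$ be any $\Gamma$-space, and let $\rho$ be an invariant measure on $Y\times X$ with the same marginal on $Y$ as $\alpha$. Then $\alpha\otimes_Y\rho$-a.e.\ point is a split point.
\end{proposition}

\begin{proof}
In Steps 1--4 we show that almost every $p$ is generic for $\kappa_p$. In Step 5 we show that $\kappa_p$ is ergodic.

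Put $W=Y\times X$. Let $(U,V,\xi)$ have law $\alpha\otimes_Y\rho$, and write $w=(V,\xi)$. Let $\omega$ be independent of $(U,w)$ with law $\PP$, and write $b=(\omega,U,w)$. Fix a bounded Borel $u$ on $\Omega$, and fix $\phi\in C(Z)$ and $\psi\in C(W)$. Put
\[
a_n(b)=Q_n(u\otimes\phi\otimes\psi)(b),\qquad a(b)=\int u\,d\PP\int\phi\otimes\psi\,d\kappa_{(U,w)} .
\]
We must show that $a_n\to a$ almost surely. As $u$ can be replaced by $-u$, it suffices to show that the event $E=\{\limsup a_n>a\}$ is null.

\medskip
\emph{Step 1: Selected lengths.} Choose Borel functions $N_j(b)\ge j$ with $a_{N_j}\to\limsup_n a_n$ everywhere. Given $b$, draw $h_j$ from $\eta_{N_j(b)}$, and put
\[
(\omega_j,U_j,w_j)=h_j(\omega,U,w).
\]
Regard $\Omega$ as a Borel subset of a compact metric space. After passing to a subsequence, $(b,\omega_j,U_j,w_j)$ converges in law to some $(b,\omega_*,U_*,w_*)$. Let $V_j$ and $V_*$ denote the $Y$-coordinates of $w_j$ and $w_*$.

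Since $N_j\to\infty$, \eqref{e:erg} and bounded convergence give $\E\Psi(\omega_j,w_j)\to\int\Psi\,d(\PP\otimes\rho)$ for every bounded Borel $\Psi$. So $(\omega_*,w_*)$ has law $\PP\otimes\rho$, and Lemma \ref{l:borel} gives
\begin{equation}\label{e:limit}
\E\big[\chi(b)\Psi(\omega_j,w_j)\Phi(b,U_j,w_j)\big]\to\E\big[\chi(b)\Psi(\omega_*,w_*)\Phi(b,U_*,w_*)\big]
\end{equation}
for bounded Borel $\chi,\Psi$ and continuous $\Phi$. The points $w$ and $(U,V)$ are almost surely regular. Combining \eqref{e:generic} with \eqref{e:limit}, we find that, conditionally on $b$,
\begin{equation}\label{e:marg}
(\omega_*,w_*)\text{ has law }\PP\otimes m_w,\qquad(\omega_*,U_*,V_*)\text{ has law }\PP\otimes m_{(U,V)} .
\end{equation}

\medskip
\emph{Step 2: Equivariance.} Fix $h\in H$, and let it act on $(\omega_*,U_*,w_*)$ while leaving $b$ fixed. We claim that this preserves the limit law. Before the limit, the action changes the law by at most $\sup_{n\ge j}\norm{h\eta_n-\eta_n}$ in total variation, and this tends to $0$ by (S1). Let $\chi$, $\Psi$ and $\Phi\in C(Z)$ be continuous. The composition of $\chi(b)\Psi(\omega,w)\Phi(z)$ with $h$ is
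\[
\sum_{\gamma\in\Gamma}\chi(b)\,\1_{\{c(h,\omega)=\gamma\}}\Psi(h(\omega,w))\,\Phi(\gamma z).
\]
We can apply \eqref{e:limit} to each term. For a finite set $A\subset\Gamma$, the probability that $c(h,\omega_j)\notin A$ tends to $\PP\{c(h,\cdot)\notin A\}$, which is small when $A$ is large. So we can pass to the limit in the sum, and the claim follows.

Let $\Lambda_{\omega,w}$ be the conditional law of $(b,U_*)$ given $(\omega_*,w_*)=(\omega,w)$. By uniqueness of disintegrations and Fubini's theorem, for $\PP\otimes\rho$-a.e.\ $(\omega,w)$ we have
\begin{equation}\label{e:equiv}
\Lambda_{h(\omega,w)}=(\mathrm{id}\times c(h,\omega))_*\Lambda_{\omega,w}\qquad\text{for every $n$ and $\eta_n$-a.e. }h .
\end{equation}

\medskip
\emph{Step 3: The main estimate.} For a bounded Borel function $\Phi$ on $(Z\times Y)^2$, define
\begin{align*}
D_\Phi(\omega_*,w_*)&=\E\big[\1_E(b)\,\Phi(U,V,U_*,V_*)\mid\omega_*,w_*\big],\\
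\bar\Phi(U,V,V_*)&=\E\big[\Phi(U,V,U_*,V_*)\mid U,V,V_*\big].
\end{align*}
We take the version of $D_\Phi$ given by the kernel $\Lambda$. By \eqref{e:marg}, $\bar\Phi(U,V,\cdot)$ is the conditional expectation of $\Phi(U,V,\cdot,\cdot)$ on the coordinate $Y$ under $m_{(U,V)}$. We claim that
\begin{equation}\label{e:main}
\E\,D_\Phi^2\le\norm{\Phi}_\infty\,\E|\bar\Phi| .
\end{equation}
We can approximate $\Phi$, in $L^2$ of the law of $(U,V,U_*,V_*)$, by continuous functions with the same bound. So we may assume that $\Phi$ is continuous. Then \eqref{e:limit} gives
\begin{equation}\label{e:D}
\E\,D_\Phi^2=\lim_j\E\big[\1_E(b)\,\Phi(U,V,U_j,V_j)\,D_\Phi(\omega_j,w_j)\big].
\end{equation}

Given $b=(\omega,U,w)$, draw $(\tilde b,\zeta)$ from $\Lambda_{\omega,w}$. Let $\widetilde U,\widetilde V$ denote the $Z$- and $Y$-coordinates of $\tilde b$, and define a random continuous function on $Z\times Y\times Z$ by
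\[
\Theta(z_1,y,z_2)=\Phi(U,V,z_1,y)\,\Phi(\widetilde U,\widetilde V,z_2,y).
\]
By \eqref{e:equiv}, the expectation on the right of \eqref{e:D} equals
\begin{equation}\label{e:D2}
\E\big[\1_E(b)\1_E(\tilde b)\;Q_{N_j(b)}(1\otimes\Theta)(\omega,U,V,\zeta)\big].
\end{equation}

The triple $(\omega,\zeta,V)$ has the law of $(\omega_*,U_*,V_*)$, which is $\PP\otimes\bar\alpha$ by \eqref{e:marg}. Moreover, $U\perp(\omega,w)\mid V$, and $\zeta$ was drawn using only $(\omega,w)$. Therefore
\[
(\omega,U,V,\zeta)\quad\text{has law}\quad\PP\otimes(\alpha\otimes_Y\bar\alpha).
\]
This law does not depend on $X$ or on the selected lengths, and the hypothesis applies to it. Almost surely $(U,V,\zeta)$ is a split point, and the averages at $(\omega,U,V,\zeta)$ converge for all continuous functions simultaneously. In particular, the average in \eqref{e:D2} tends to $\int\Theta\,dm_{(U,V,\zeta)}$. This measure is split and its first marginal is $m_{(U,V)}$, so
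\[
\Big|\int\Theta\,dm_{(U,V,\zeta)}\Big|\le\norm{\Phi}_\infty\int|\bar\Phi(U,V,y)|\,dm_V(y).
\]
Bounded convergence in \eqref{e:D2} now gives \eqref{e:main}.

\medskip
\emph{Step 4: Genericity.} Let $\phi_0(U,V,V_*)=\E[\phi(U_*)\mid U,V,V_*]$, and take $\Phi=\phi(U_*)-\phi_0(U,V,V_*)$. Then $\bar\Phi=0$, so $D_\Phi=0$ by \eqref{e:main}. Hence
\begin{align*}
\E\big[\1_E\limsup_n a_n\big]
&=\E\big[\1_E\,u(\omega_*)\,\psi(w_*)\,\phi(U_*)\big]\\
&=\E\big[\1_E\,u(\omega_*)\,\psi(w_*)\,\phi_0(U,V,V_*)\big]=\E[\1_E\,a].
\end{align*}
The first equality is \eqref{e:limit}. The last follows from \eqref{e:marg} and the definition of $\kappa_{(U,w)}$. So $E$ is null. Letting $u,\phi,\psi$ run through countable dense families, we conclude that $\alpha\otimes_Y\rho$-a.e.\ $p$ is generic for $\kappa_p$.

\medskip
\emph{Step 5: Ergodicity.} We check that $\bar\alpha$ also satisfies the hypothesis of the proposition. It is invariant, so it is carried by regular points and $\int m_p\,d\bar\alpha(p)=\bar\alpha$. Lemma \ref{l:split}(b) with $\rho=\bar\alpha$, together with the hypothesis on $\alpha$, gives
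\[
\bar\alpha\otimes_Y\bar\alpha=\int m_p\,d(\alpha\otimes_Y\bar\alpha)(p).
\]
Almost every $m_p$ here is split and ergodic. By Lemma \ref{l:reg}(a), $\bar\alpha\otimes_Y\bar\alpha$-a.e.\ point is therefore a split point.

Applying Steps 1--4 to $\bar\alpha$, we see that $\bar\alpha\otimes_Y\rho$-a.e.\ $p'$ is generic for $\kappa_{p'}$. By Lemma \ref{l:split}(b), the same is then true of $\kappa_p$-a.e.\ $p'$, for $\alpha\otimes_Y\rho$-a.e.\ $p$. The marginals of $\kappa_p$ on $Z\times Y$ and $Y\times X$ are ergodic, so $\kappa_{p'}=\kappa_p$ for $\kappa_p$-a.e.\ $p'$. Thus $\kappa_p$-a.e.\ point is generic for $\kappa_p$. By Lemma \ref{l:reg}(a), $\kappa_p$-a.e.\ point is also generic for an ergodic measure. Hence $\kappa_p$ is ergodic.
\end{proof}

\section{The return times theorem}\label{s:rtt}

\subsection{The closure theorem}

\begin{theorem}\label{t:closure}
Fix an averaging scheme for $\Gamma$. Let $z$ be a completely regular point of a $\Gamma$-space $Z$, and let $\mu$ be an invariant measure on a $\Gamma$-space $X$. Then $(z,x)$ is completely regular for $\mu$-a.e.\ $x$.
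\end{theorem}

\begin{proof}
Put $m=m_z$, $Y=Z^\N$ and $\nu=m^{\otimes\N}$, and let $y$ have law $\nu$. By Lemma \ref{l:cube}(d), $(z,y)$ is almost surely completely regular. Let $\alpha_r$ be the law of $(z,y)^{[r]}$ on $Z^{[r]}\times Y^{[r]}$. It is carried by regular points, and its marginal $\nu^{[r]}$ on $Y^{[r]}$ is invariant. By Lemmas \ref{l:cube}(c) and \ref{l:reg}(c),
\begin{equation}\label{e:abar}
\bar\alpha_r=\int(m_{(z,y)})^{[r]}\,d\nu(y)=(m\otimes\nu)^{[r]} .
\end{equation}

We first show that $\alpha_r$ satisfies the hypothesis of Proposition \ref{p:key}. Let $z_0$ be independent of $y$ with law $m$. The map $(z_0,(z_1,z_2,\dots))\mapsto(z_0,z_1,z_2,\dots)$ is an isomorphism of $\Gamma$-spaces from $Z\times Y$ to $Y$, and it carries $m\otimes\nu$ to $\nu$. So $(z,y,z_0)$ is almost surely completely regular. Write
\[
(z,y,z_0)^{[r]}=(U_r,V_r,\zeta_r).
\]
By Lemma \ref{l:cube}(a), under this isomorphism $(U_r,(\zeta_r,V_r))$ has the same law as $(U_r,V_r)$. Lemma \ref{l:kal} then gives
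\begin{equation}\label{e:finetti}
U_r\perp\zeta_r\mid V_r\qquad\text{for every }r .
\end{equation}
The pair $(\zeta_r,V_r)$ has law $(m\otimes\nu)^{[r]}$. By \eqref{e:abar} and \eqref{e:finetti}, the law of $(U_r,V_r,\zeta_r)$ is therefore $\alpha_r\otimes_{Y^{[r]}}\bar\alpha_r$.

The next cube is obtained by adjoining a sample $(U',V',\zeta')$ from $m_{(U_r,V_r,\zeta_r)}$. For $r+1$, statement \eqref{e:finetti} reads $(U_r,U')\perp(\zeta_r,\zeta')\mid(V_r,V')$. This implies
\[
U'\perp\zeta'\mid(U_r,V_r,\zeta_r,V'),
\]
which says that $m_{(U_r,V_r,\zeta_r)}$ is almost surely split. So the hypothesis of Proposition \ref{p:key} holds for $\alpha_r$.

Now let $x$ be independent of $y$ with law $\mu$, and put $\rho_r=(\nu\otimes\mu)^{[r]}$. This measure is invariant by Lemma \ref{l:cube}(b). We prove by induction on $r$ that $(z,y,x)^{[r]}$ is defined and has law $\alpha_r\otimes_{Y^{[r]}}\rho_r$.

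For $r=0$ this is clear, since $z$ is not random. Assume it for $r$. By Proposition \ref{p:key}, $(z,y,x)^{[r]}$ is almost surely a split point. In particular it is regular, so $(z,y,x)^{[r+1]}$ is defined. The law of the latter is split by Lemma \ref{l:split}(a), and its marginals are $\alpha_{r+1}$ and $\rho_{r+1}$ by Lemma \ref{l:cube}(a). This completes the induction.

Thus $(z,y,x)$ is almost surely completely regular. By Lemma \ref{l:cube}(a), so is $(z,x)$.
\end{proof}

\begin{remark}
If $\Omega$ is a point, $H=\Gamma=\Z$, $c(h)=h$, and $\eta_n$ is uniform on $\{1,\dots,n\}$, then (S2) is Birkhoff's theorem. The argument below then gives a proof of Theorem \ref{t:Z}.
\end{remark}

\subsection{Application to spheres, balls and convolution powers}

\begin{theorem}\label{t:main}
The $k$-term return times theorem holds for every $k\ge1$ in each of the following cases.
\begin{enumerate}
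\item $\Gamma$ is free of finite rank at least two, and $\beta_n=\sigma_{2n}$ or $\beta_n=\sigma_{2n+1}$.
\item $\Gamma$ is a countable group, $\theta$ is a symmetric probability measure on $\Gamma$, and $\beta_n=\theta^{*2n}$ or $\beta_n=\theta^{*(2n+1)}$.
\item $\Gamma$ is a lattice of orientation-preserving isometries of $\mathbb H^d$ with $d\ge2$, the point $o$ has trivial stabilizer in $\Gamma$, and $\beta_t$ is uniform on $\{\gamma:\dist(o,\gamma o)\le t\}$, with $t\to\infty$ through the reals.
\end{enumerate}
That is, for every $(X_1,\mu_1)$ and $f_1\in L^\infty(\mu_1)$ and for a.e.\ $x_1$, for every $(X_2,\mu_2)$ and $f_2\in L^\infty(\mu_2)$ and for a.e.\ $x_2$, and so on up to $x_k$, the averages \eqref{e:rt} converge.
\end{theorem}

\begin{proof}
Use the scheme for $\Gamma_0$ given by Proposition \ref{p:free}, \ref{p:walk} or \ref{p:lattice}. Let $\mathcal W$ be the class of weights $a(g)=\phi(gz)$, where $Z$ is a $\Gamma$-space, $\phi:Z\to\C$ is continuous, and $z\in Z$ is completely regular for this scheme. Taking $Z$ to be a point shows that $1\in\mathcal W$. By the same propositions, every weight in $\mathcal W$ is $0$-good.

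Let $a\in\mathcal W$ be given by $Z,\phi,z$. Let $\Gamma$ act on a probability space $(X,\mu)$, and let $f$ be a measurable function with values in a closed disc $\mathbb D$. Make $\mathbb D^\Gamma$ a $\Gamma$-space by $(\gamma v)(g)=v(g\gamma)$. The map $\pi(x)=(f(gx))_{g\in\Gamma}$ is measurable and equivariant, so $\pi_*\mu$ is invariant. By Theorem \ref{t:closure} for $\Gamma_0$, the point $(z,\pi(x))$ is completely regular for $\mu$-a.e.\ $x$. With $\phi_1(v)=v(e)$, we have
\[
a(g)f(gx)=(\phi\otimes\phi_1)\big(g(z,\pi(x))\big).
\]
So this weight belongs to $\mathcal W$ for a.e.\ $x$. By induction on $k$, every weight in $\mathcal W$ is $k$-good for every $k$.
\end{proof}

\begin{corollary}[Wiener-Wintner theorem]\label{c:WW}
In each case of Theorem \ref{t:main}, let $\Gamma$ act on a probability space $(X,\mu)$ and let $f\in L^\infty(\mu)$. There is one set of full measure on which $\sum_g\beta_n(g)f(gx)\varrho(g)$ converges for every finite-dimensional unitary representation $\varrho$ of $\Gamma$.
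\end{corollary}

\begin{proof}
Take $x$ for which $g\mapsto f(gx)$ is $1$-good. Let $\Gamma$ act by left translation on the compact group $\overline{\varrho(\Gamma)}$ with its Haar measure, and use the matrix entries as functions. Then $\sum_g\beta_n(g)f(gx)\varrho(g)M$ converges for almost every matrix $M$ in that group. Multiply by $M^{-1}$.
\end{proof}

\begin{remark}
By Lemma \ref{l:reg}(c), the measures $m_{(z,x)}$ form the ergodic decomposition of $m_z\otimes\mu$. In particular, if all the systems are weakly mixing for $\Gamma_0$, then the limit along the even spheres, the even convolution powers or the balls is $\prod_i\int f_i\,d\mu_i$.
\end{remark}

\appendix
\section{Proof of \texorpdfstring{\eqref{e:suff}}{the ergodicity condition} for free groups}\label{a:sector}

Ergodicity of this boundary action is known from \cite{Buf,BN13}. We include a proof for completeness, in the notation of \S\ref{ss:free}. It is enough to take $u=\1_{[v]}$, where $[v]$ is the set of infinite words beginning with a nonempty reduced word $v$.

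For $n\ge|v|$ we have $Q_nu=\PP([v]\mid\omega_{n+1})$. This tends to $\PP([v])$ because the Markov chain is irreducible and aperiodic.

For a finite set $A\subset\Gamma$, put $L(A)f=\sum_{g\in A}f\circ g$. Call a sequence of sets $(A_n)$ \emph{negligible} if $q^{-n}\norm{L(A_n)f}_2\to0$ for every $f\in\HH$.

The spheres $S_n$ are negligible \cite{Gui}. Indeed, $L(S_n)/\#S_n=p_n(\Pi)$, where $\Pi=L(S_1)/(q+1)$ and the polynomials $p_n$ satisfy
\[
(q+1)\,t\,p_n(t)=q\,p_{n+1}(t)+p_{n-1}(t)\qquad(n\ge1).
\]
For $|t|<1$, both roots of $q\lambda^2-(q+1)t\lambda+1$ lie in the open unit disc, so $p_n(t)\to0$. We have $|p_n|\le1$ on the spectrum of $\Pi$, and $\Pi$ has no eigenvector in $\HH$ with eigenvalue $\pm1$. The claim follows from the spectral theorem.

Let $S_n(v)$ consist of the words of $S_n$ that begin with $v$, and let $S_n(v;t)$ consist of those that also end with the letter $t$. For a letter $s$ and for $n$ large,
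\[
S_n(s)=s\big(S_{n-1}\setminus S_{n-1}(s^{-1})\big),\qquad S_n(v;t)=\big(S_{n-1}(v)\setminus S_{n-1}(v;t^{-1})\big)t .
\]
Let $\delta<\infty$ be the supremum of $\limsup_nq^{-n}\norm{L(S_n(s))f}_2$ over all letters $s$ and all $f$ in the unit ball of $\HH$. Since $\HH$ is $\Gamma$-invariant, the first identity gives $\delta\le\delta/q$. So the sets $S_n(s)$ are negligible. If $v=v's$, then $S_n(v)=v'S_{n-|v'|}(s)$, so the sets $S_n(v)$ are negligible too. The same argument, with the second identity, shows that the sets $S_n(v;t)$ are negligible.

Finally, for $n\geq|v|$,
\[
Q_n(u\otimes f)(\omega,x)=q^{-n}\Big[L\big(S_n(v)\setminus S_n(v;\omega_{n+1}^{-1})\big)f\Big]\big((\omega_1\cdots\omega_n)^{-1}x\big).
\]
There are finitely many values of $\omega_{n+1}$, so the right-hand side tends to $0$ in $L^2$ for every $f\in\HH$. \qed

\end{document}
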